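# Viscous self-similar implosion for the three-dimensional compressible Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** The known implosions of a viscous compressible fluid are perturbations of Euler implosions and require an adiabatic exponent $\gamma<1+2/\sqrt3$. For every $\gamma>1+2/\sqrt3$ other than $\gamma=3$, we construct a smooth, decaying, exactly self-similar blow-up solution of the three-dimensional compressible Navier–Stokes equations. Viscosity, pressure and inertia all act at leading order. We deduce finite-time blow-up from smooth, finite-energy data without vacuum. For $\gamma=3$ no such radial profile exists. The proof is not computer-assisted.

## 1. Introduction

We consider, on $\mathbb R^3$,
$$\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \rho(\partial_tu+u\cdot\nabla u)+\nabla\rho^\gamma=\mu\Delta u+(\mu+\lambda)\nabla\operatorname{div}u,\tag{1.1}$$
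with constants $\gamma>1$, $\mu>0$ and $2\mu+3\lambda\ge0$.

**Known results.** Merle, Raphaël, Rodnianski and Szeftel [1] constructed smooth self-similar Euler implosions and used them to prove blow-up for (1.1) [2]. They treat viscosity as a perturbation, which their profiles allow only when
$$\gamma<\gamma_c:=1+2/\sqrt3\approx2.155 .$$
In this range blow-up is known outside a countable set of exponents [2], for $\gamma=7/5$ [3], and for $\gamma=5/3$ [4]. The extensions to non-radial data [5] and to heat-conducting fluids [6] have the same restriction. To our knowledge, no blow-up from smooth vacuum-free data was known for any $\gamma\ge\gamma_c$.

We also know of no earlier smooth, decaying, backward self-similar solution of (1.1). For incompressible fluids, Leray's self-similar solutions are excluded by [7, 8]. For heat-conducting compressible fluids, radial ones are excluded under smallness or integrability conditions [9].

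**New results.** For radial flows the viscous term is $(2\mu+\lambda)\nabla\operatorname{div}u$, and we rescale so that $2\mu+\lambda=1$. Radial solutions invariant under the scaling of (1.1) have, for $t<0$, the form
$$\rho=|t|^{-1/\gamma}R(y),\qquad u=-\frac{x}{|t|}\,w(y),\qquad y=\frac{|x|}{|t|^{\beta}},\qquad \beta=\frac{\gamma+1}{2\gamma}.\tag{1.2}$$

**Theorem 1.** *Let $\gamma>\gamma_c$, $\gamma\ne3$. Then (1.1) has a solution (1.2) with $R>0$ and $w$ smooth and even. There is $c_\infty>0$ such that, for all $j\geq0$ and $y\ge1$,*
$$|(y\partial_y)^jw|+\big|(y\partial_y)^j\big(y^{2/(\gamma+1)}R-c_\infty\big)\big|\le C_jy^{-1/\beta}.\tag{1.3}$$

**Theorem 2.** *Let $\gamma>\gamma_c$, $\gamma\ne3$. There are $T>0$ and radial data at time $-T$, with $\rho_0>0$, $\rho_0-1\in C_c^\infty$ and $u_0\in H^\infty$, whose solution is smooth on $[-T,0)$ and blows up at $t=0$. Locally uniformly in $X\in\mathbb R^3$, as $t\uparrow0$,*
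$$|t|^{1/\gamma}\rho(t,|t|^\beta X)\to R(|X|),\qquad |t|^{1-\beta}u(t,|t|^\beta X)\to-Xw(|X|).$$

This includes $\gamma=7$, the usual exponent for water. Together with [2], it gives blow-up for all $\gamma>1$ outside a countable set. The exclusion of $\gamma=3$ from Theorem 1 is necessary.

**Proposition 3.** *If $\gamma=3$, or if the dimension is two and $\gamma>1$, every smooth solution (1.2) with $R>0$ has $R$ nondecreasing.*

We do not decide whether blow-up occurs at $\gamma=3$ or at $\gamma=\gamma_c$.

**Method.** We shoot in the central density. When it is large, the solution is trapped in a subsonic region. When it is small, the solution first builds a dense wall and then follows an inviscid collapsing-cavity flow of the kind studied by Hunter [10]. A logarithmic correction left by the viscous core prevents it from crossing the sonic line. A topological argument finds a decaying profile between these two regimes.

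## 2. The profile equation

Set
$$v=\beta-w,\quad P=R^\gamma,\quad D=3w+yw',\quad E=D-\tfrac1\gamma,\quad J=y^2Rv,$$
$$\varepsilon=1/J,\qquad p=\varepsilon P,\qquad \delta=v-\gamma p .$$
The quantity $J$ is a local Reynolds number. A dot denotes $\partial_\tau=vy\,\partial_y$. Equations (1.1) become $\dot R=ER$ and $\dot P+\dot D=J(w-w^2+\dot w)$, that is,
$$\dot w=v(E-A),\qquad \varepsilon\dot E=Q+\delta E,\qquad \dot P=\gamma EP,\qquad \dot J=(1+w)J,\tag{2.1}$$
where
$$A(w)=3w-\tfrac1\gamma,\qquad Q(w)=w(1-w)-vA=2\big(w-\tfrac1\gamma\big)\big(w-\tfrac\beta2\big).$$

*Proof of Proposition 3.* If $\gamma=3$ then $Q\ge0$. In dimension two the equation for $E$ is the same, with $A=2w-1/\gamma$ and $Q=w^2-2w/\gamma+\beta/\gamma>0$.

At $y=0$ we have $E=0$ and $v>0$. While $v>0$ we have $\dot E\ge(Jv-\gamma P)E$, and the coefficient has a negative limit as $\tau\to-\infty$. Hence $E\ge0$ and $R'\ge0$. At a first zero of $v$ we would have $E=vyR'/R=0$, so $yw'=-A(\beta)<0$, which is impossible. ∎

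From now on $\gamma>\gamma_c$ and $\gamma\neq3$. Let $w_-<w_+$ be the roots of $Q$, and put
$$b(w)=\gamma A-1-w=(3\gamma-1)w-2,\qquad w_*=\frac2{3\gamma-1}.$$
The condition $\gamma>\gamma_c$ says exactly that $w_*<w_-$.

The variables $m=w-\varepsilon(P+D)$ and $K=pv^\gamma$ satisfy
$$\dot m=2w^2-(1+w)m,\qquad \dot K=bK,\qquad \varepsilon D=f(w):=w-m-K(\beta-w)^{-\gamma}.\tag{2.2}$$
For fixed $m$ and $K>0$, the function $f$ is strictly concave, with $f'=\delta/v$. Its maximum $h$ is attained at $w_s=\beta-(\gamma K)^{1/(\gamma+1)}$. Differentiation gives
$$\dot h=Q(w_s)+(w_s-w)(3\beta+2w-2w_s)-(1+w)h,\tag{2.3}$$
$$\varepsilon\ddot E=(\delta+\varepsilon\gamma E)\dot E-\Gamma(w,E),\tag{2.4}$$
where
$$\Gamma(w,E)=v(E-Q')(E-A)+(vE+Q)(\gamma E-1-w).$$

With $J$ as independent variable, (2.1) is a Briot–Bouquet system at $(w,E,P)=(\frac1{3\gamma},0,a)$ with nonpositive eigenvalues. For each $a\ge0$ it therefore has a unique solution analytic in $J$, depending analytically on $a$. We call it the *trajectory* of $a$, and normalise $\tau$ by $Je^{-(1+1/(3\gamma))\tau}\to1$ as $\tau\to-\infty$. For $a>0$, the formula $y^2=J/(Rv)$ gives a profile smooth at the origin.

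A trajectory *falls* when $E$ first reaches $-2$, and we stop it there. Let $\mathcal F$ be the set of $a>0$ whose trajectory falls.

Before the fall $A(w)>-2$, so $w>-2/3$ and $\dot J\ge J/3$. Since $(Jm)^{\cdot}=2Jw^2\ge0$ and $D\ge-2$,
$$-C\varepsilon\le m\le\beta+2\varepsilon,\qquad 0\le p\le\beta+C\varepsilon,\qquad \dot w\ge-C,\tag{2.5}$$
uniformly for bounded $a$. Thus $D$ is bounded on bounded intervals, $v$ stays positive, and a trajectory that does not fall is global. Also, $K$ is bounded for large $\tau$.

Initially $E>0$. At a zero of $E$ we have $\dot E=JQ(w)$, and $\ddot E>0$ if $w=w_-$. Consequently:

> **(E)** An interval on which $E<0$ can begin only at a point with $w_-<w\le w_+$. Throughout such an interval, $w\le w_+$.

**Lemma 2.1.**
*(a) The set $\mathcal F$ is open, and the time of the fall is continuous on it.*
*(b) If a trajectory does not fall and $E<0$ for all large $\tau$, it gives a profile as in Theorem 1.*

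*Proof.* (a) We have $\Gamma(w,-2)=v(2+Q')(2+A)+(2v-Q)(2\gamma+1+w)$. For $0\le w\le w_+$ every factor is positive. For $w<0$ this equals
$$v(2+A)(2\gamma+3+w+Q')-w(1-w)(2\gamma+1+w),$$
which is also positive. If $\dot E=0$ at the fall, then $\ddot E<0$ by (2.4), so $E<-2$ just before. Hence the fall is transversal.

(b) Here $P$ and $D$ are bounded, so $w=m+O(\varepsilon)$ and $\dot m=-m(1-m)+O(\varepsilon)$. By (2.5), $m\to0$, and then $|w|\le e^{-(1-o(1))\tau}$. So $Je^{-\tau}$ and $Jm$ converge, and $w=O(\varepsilon)$.

Next,
$$\varepsilon\dot D=\delta D+w(1-w)-3vw+p=\delta D+O(\varepsilon),\qquad\delta\to\beta .$$
Since $D$ is bounded, integration from $\tau=\infty$ gives $D=O(\varepsilon)$. Differentiating and repeating gives the same bound for all derivatives of $D$ and $w$. Integrating $\dot P/P=\gamma D-1$ and $\dot y/y=\beta-w$ yields (1.3). ∎

## 3. The inviscid limit

Setting $\varepsilon=0$ gives the *Euler system*
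$$\dot w=v(E-A),\qquad\dot p=p(\gamma E-1-w),\qquad E=-Q/\delta .\tag{3.1}$$
This is the phase portrait of [1] at speed $r=1/\beta$. On its orbits $\delta\dot E=\Gamma$.

A state is *subsonic* if $\delta<0$ (that is, $w>w_s$) and *supersonic* if $\delta>0$. Let $S_\pm$ be the points of the sonic line $\delta=0$ with $w=w_\pm$, and let $K_+<K_-$ be the values of $K$ there. We note two inequalities for (3.1):
$$-\delta\ge(\gamma+1)(w-w_s)\quad\text{if }\delta\le0,\tag{3.2}$$
$$\dot m=(1+w)p-w(1-w)\le-c\quad\text{if }\delta\ge0\text{ and }w\ge w_* .\tag{3.3}$$
The first follows by differentiating $\delta$ in $w$ at fixed $K$. The second holds because the convex function $(1+w)v/\gamma-w(1-w)$ is negative at $\beta$ and equals $-Q(w_*)<0$ at $w_*$.

We use Tikhonov's theorem in the following form.

> **(T)** Suppose that, along a sequence of solutions at some instant, $\varepsilon\to0$, $(w,p)$ converges and $E$ is bounded. If the limit is subsonic (supersonic), the solutions converge at later (earlier) times to the Euler orbit, as long as that orbit has $\delta\neq0$. Away from the initial instant the convergence is smooth and $E=-Q/\delta+O(\varepsilon)$.

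This holds because each derivative $E_j$ of $E$ solves a damped linear equation $\varepsilon\dot E_j=(\delta+O(\varepsilon))E_j+\cdots$, where the omitted terms involve only lower derivatives.

**Lemma 3.1.** *Take trajectories with $a$ bounded, and times $\tau_n\to\infty$ before their falls with $K(\tau_n)\ge c>0$. Put $t=\tau-\tau_n$. Along a subsequence, the time remaining until the fall tends to some $t_*\in[0,\infty]$, and $(w,m,K)$ converges on $(-\infty,t_*)$. This limit trajectory has $0\le m\le\beta$, $h\ge0$, and the following properties.*

*(a) On an interval where $h>0$ it solves (3.1) with $E\geq-2$, apart from at most one jump. A jump goes from the supersonic to the subsonic root of $f$. Away from it the convergence is smooth.*

*(b) If $h(t)=0$ with $t\le t_*$, then $Q(w_s)\le0$. If moreover $t<t_*$, the state is $S_+$ or $S_-$.*

*(c) If at a time $t\le t_*$ both $h$ and $K_+-K\ge0$ are small, the trajectory is subsonic on $[t-t_0,t)$, for a fixed $t_0>0$.*

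*Proof.* The functions $m$ and $\log K$ are uniformly Lipschitz. Since $\dot w\ge-C$, Helly's theorem gives a pointwise limit of $w$ with only upward jumps. Also $v\gtrsim K^{1/\gamma}$, so $D=3w+\dot w/v$ is locally bounded in $L^1$. Hence $f(w)=0$ almost everywhere in the limit, and (T) gives (a).

At a zero of $h$ we have $w\to w_s$, so (2.3) gives $\dot h=Q(w_s)$. Since $h\ge0$, (b) follows.

In (c), going backward, $w$ is near $w_+$ and so $K<K_+$. By (b), $h>0$. If the trajectory were supersonic, it would remain so backward by (a). Then (2.3) gives $\dot h\ge c\sqrt h$, because $Q(w_s)>0$ and $w_s-w\asymp\sqrt h$. So $h$ would vanish a short time earlier with $K<K_+$, contradicting (b). ∎

**Lemma 3.2.**
*(a) The set $\mathcal F$ is bounded.*
*(b) Let $K^*>K_-$. For $\tau$ sufficiently large, no trajectory with $a\in\overline{\mathcal F}$ has both $E\ge0$ and $K\ge K^*$.*

*Proof.* Put $z=1/(\gamma p)$. Then
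$$\dot z=z(1+w-\gamma E),\qquad\dot E=\gamma P\,\big(zQ-(1-zv)E\big).$$
In the subsonic region $w<w_-$, we may use $w$ and the Euler value $E=zQ/(1-zv)$ as coordinates. For $w_*<\omega<w_-$, let $\mathcal T_\omega$ be the rectangle $0\le w\le\omega$, $0\le E\le A(\omega)$.

The Euler flow preserves the bottom side and points inward on the vertical sides. On the top side $\Gamma>0$, so $\dot E<0$. Hence its time-one map sends $\mathcal T_\omega$ into the interior of $\mathcal T_\omega$ relative to $\{z\ge0\}$.

Suppose a trajectory has $(w,z)\in\mathcal T_\omega$, $E\ge0$ bounded and $P$ large. By Tikhonov's theorem with large parameter $P$, it follows the Euler flow for unit time. Meanwhile $w<w_-$, so $E\ge0$ by (E), and $P$ increases. By iteration it never falls. For large $a$ this applies near $\tau=-\infty$, which proves (a).

If (b) fails along a sequence of times, take a limit trajectory. Near $t=0$ we have $w_s<w_-$. There are two cases.

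- If $E\ge0$ on a fixed interval after $t=0$, the limit is subsonic there. It cannot be sonic, and supersonic states would have $E=-Q/\delta<0$.
- Otherwise, by (E), at times $t\to0$ we have $E=0$ and $w>w_-$. So $\delta\le-c$, and (T) applies.

In both cases the trajectories follow a subsonic Euler orbit starting with $K>K_-$ and $w>0$. We show that it enters some $\mathcal T_\omega$.

While $w\ge w_-$, the quantity $K$ grows exponentially, and (3.2) gives $\delta\le-c$ and $E>-1$. Since $K$ is bounded, $w$ crosses $w_-$, where $E=0$. If instead the orbit starts with $w<w_-$, then as long as $E\ge A(w_-)$, $w$ increases and $p$ grows exponentially. So $E$ drops below $A(w_-)$, and does so before $w$ reaches $w_-$.

Thus these trajectories, and those with nearby parameters, never fall. This contradicts $a\in\overline{\mathcal F}$. ∎

Put $\vartheta=1-1/\gamma$ and $p_c=\beta(1-\beta)/(1+\beta)$. The point $S_c=(\beta,p_c)$ is a saddle of (3.1). Its eigenvalues are $-(1+\beta)$, along the line $w=\beta$, and $\vartheta(1+\beta)$. Its unstable branch in $w<\beta$ is the *cavity orbit*.

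**Lemma 3.3.**
*(a) The cavity orbit reaches the sonic line at a point with $w_-<w\le w_+$.*
*(b) If $\gamma>6$, neither the cavity orbit nor any limit trajectory reaches $S_+$.*

*Proof.* The line through $S_c$ and $S_\pm$ is $Z:=-\delta-L(w-w_\pm)=0$. If the sonic end has $w=\beta/2$, then $L=\frac{2\gamma(\gamma-1)}{3\gamma+1}$. If it has $w=1/\gamma$, then $L=\frac{\gamma(\gamma+1)}{3\gamma+1}$. In both cases $L<\gamma$. We have
$$\dot Z=E\big(\gamma^2p-(L-1)v\big)-\gamma p(1+w)+(L-1)vA.\tag{3.4}$$
On the line, $E=2(w-w_\mp)/L$ and $\dot Z=vB$, where
$$B=(L-1)(A-E)-(2\gamma/L-1)\,\gamma p$$
is affine in $w$. At $S_c$ we have $A-E=\frac{(\gamma-1)(3\gamma+1)}{2\gamma^2}$ and $\gamma p=\frac{\gamma^2-1}{6\gamma+2}$. At the sonic end we have $\gamma p=v$ and $E=\pm\frac{|\gamma-3|}{2\gamma L}$. We check the sign of $B$ at both ends.

- *Line to $S_-$, $\gamma<3$: $B<0$.* This is clear if $L\le1$. Otherwise $L<6/5$, $A-E<2$, $2\gamma/L-1>4$ and $\gamma p>1/3$.
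- *Line to $S_-$, $\gamma>3$: $B<0$.* Bound $L-1$ by $L$. At $S_c$ the claim reduces to $2\gamma^2-3\gamma-1>0$. At $S_-$ the first term is below $\frac45+\frac12$, and the second is at least $\frac43$.
- *Line to $S_+$, $\gamma>6$: $B>0$.* At $S_c$ the claim is $4\gamma^4-23\gamma^3+3\gamma^2+7\gamma+1>0$. At $S_+$ we have $L>3$, $A>\frac{17}{24}$ and $E<\frac16$. So the first term exceeds $1$, while the second is below $\frac{14}5\cdot\frac7{24}$.

(a) Use the line to $S_-$. Linearising at $S_c$ shows that the cavity orbit starts in $Z<0$, and it stays there while subsonic. So $w>w_-$, $p$ is bounded and $K$ grows exponentially. Hence the orbit reaches the sonic line, and $Q\le0$ there by (2.3). Near $S_-$ in $Z<0$, the value of $E$ is below its value on the line, so $\dot Z<0$ by (3.4). The orbit therefore cannot tend to $S_-$.

(b) Use the line to $S_+$. For subsonic states with $w>w_+$, the first term of (3.4) equals $Q\,(\gamma+(\gamma+1-L)v/|\delta|)$, which decreases in $p$. So $\dot Z\ge|Z|$ where $Z\le0$. Near $S_+$ these states also satisfy $\dot Z\ge v(LA-2)-o(1)>0$.

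By Lemma 3.1(c), any approach to $S_+$ is subsonic. It has $K<K_+$ and $w>w_+$, and hence $Z<0$. Going backward, $|Z|$ grows exponentially, which cannot continue forever. This excludes the cavity orbit.

A limit trajectory would have to enter this arc by a jump. In this region $m=w-p>m(S_+)>\frac15>w_*$. Before the jump the trajectory is supersonic with $w>m$. Going backward, $m$ increases at a definite rate by (3.3), while $K$ decreases, so $S_\pm$ are never met. This contradicts $m\le\beta$. ∎

**Lemma 3.4.** *If $\gamma\le6$, then $\Gamma(w,1/\gamma)<0$ on a neighbourhood of $[w_-,w_+]$.*

*Proof.* Put $s=w_+-w\in[0,\frac18]$. Then
$$\frac{\Gamma(w,1/\gamma)}{vw}=\Big(Q'-\frac1\gamma\Big)\Big(3-\frac2{\gamma w}\Big)-\frac1\gamma-\frac Qv .$$
The first factor is at most $\frac1{2\gamma}-4s$, and the second lies in $(0,\frac{13}7]$. Since $Q'(w_+)\le\frac14<v$, we have $-Q/v\le s<1/\gamma$. So the sum is negative whichever sign the first factor has. ∎

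## 4. The shooting argument

**Proposition 4.1.** *If $\mathcal F\neq\emptyset$, then a profile as in Theorem 1 exists.*

*Proof.* Suppose there is no such profile. By Lemma 3.2(a), there is an interval $I=[a_1,a^*]$ with $[a_1,a^*)\subset\mathcal F$ and $a^*\notin\mathcal F$. Below, $a\in I$ and all times exceed a large constant. Fix $\omega\in(w_*,w_-)$. We will show that the trajectory of $a^*$ crosses $w=\omega$ infinitely often, and that all late crossings persist on $I$.

**Step 1. For $a^*$, both $w<\omega$ and $w>\omega$ occur at arbitrarily late times.**

If eventually $w\ge\omega$, then $K$ is unbounded, which is impossible. If eventually $w\le\omega$, then eventually $E\ge0$, by (E) and Lemma 2.1(b). Lemma 3.2(b) then gives $\delta>0$. So $\dot E\ge JQ(\omega)$, which drives $w$ above $\omega$.

**Step 2. Late tangencies with $w=\omega$ come from $S_+$.**

Take a sequence of times tending to infinity at which $w=\omega$ and $\dot w=0$. There $E=A(\omega)>1/\gamma$. By Lemma 3.2(b), $\limsup K\le K_-$, so $\delta\ge c$.

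By (T), the trajectories converge backward to a supersonic Euler orbit with $E\ge-2$. This orbit stays in $w\ge\omega$, because $\dot w<0$ at supersonic states with $w=\omega$. It has $p>0$, because on $p=0$ we have $\dot w=-w(1-w)$ and $E=-Q/v\to-\infty$ backward.

By (3.3), the orbit meets the sonic line within a fixed time $C_0$, with $K<K_-$. By Lemma 3.1(b), it does so at $S_+$. If $\gamma>6$, Lemma 3.3(b) now shows that there are no late tangencies.

**Step 3. Passages near $S_+$, when $\gamma\le6$.**

Fix $0<\eta\ll\eta'\ll1$. A *passage* is a time $s$ at which $K=e^{-\eta}K_+$ and $h\le\eta'$. By Lemma 3.1 and (T), at a passage $w$ is near $w_+$ and
$$\dot K>0,\qquad\delta\le-c,\qquad E=-Q/\delta+o(1)>0,\qquad\dot E=\Gamma/\delta+o(1),\tag{4.1}$$
where $o(1)\to0$ as $s\to\infty$. Call the passage *direct* if the trajectory falls and $E<1/\gamma$ from time $s$ until the fall. Otherwise call it *indirect*. By Step 2, every late tangency is preceded within time $C_0+1$ by an indirect passage.

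*(i) Passages with $h=\eta'$ are direct.* Consider first the subsonic Euler orbit starting at $K=K_+$, $h=\eta'$. By (3.2), it has $E\le2(w-w_-)/(\gamma+1)<1/\gamma$. By (2.3), $\dot h\le-c\sqrt h$. So it soon reaches the sonic line with $w_-<w<w_+$, where $E\to-\infty$. The claim follows for small $\eta$ by continuity and (T).

*(ii) Directness is constant along a continuous family of passages.* It is an open condition by Lemma 2.1(a). We show that it is closed.

After a direct passage, $w$ decreases at a definite rate whenever $w\ge w_*$, since $A(w_*)>1/\gamma$. As the trajectory falls, (E) forces $E<0$ whenever $w\le w_-$.

A limit of direct passages is therefore followed by $E\le1/\gamma$, with $E\le0$ where $w<w_-$. The second inequality is strict, because $\dot E>0$ at a zero of $E$ there. The first is strict by Lemma 3.4. Indeed, equality at time $s$ would give $\dot E>0$ by (4.1), and equality later would give $\dot E=0<\ddot E$ by (2.4). If this trajectory did not fall, it would eventually have $w<w_-$ and $E<0$, and so would be a profile. Hence it falls, and the passage is direct.

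**Step 4. Continuation in $a$.**

Choose a late time $\tau_1$ at which $w<\omega$ for $a^*$. Move $a_1$ toward $a^*$ so that this holds on all of $I$.

By the implicit function theorem, (i) and (ii), an indirect passage after $\tau_1$ continues to a curve $s(a)$ of indirect passages. This curve cannot meet $\tau_1$ or the time of the fall. So it extends over all of $[a_1,a^*)$, and also to $a^*$ if it stays bounded. Distinct curves are disjoint.

The trajectory of $a_1$ has only finitely many passages. Hence the trajectory of $a^*$ has only finitely many indirect ones. Increasing $\tau_1$ and shrinking $I$, we may assume that it has none after $\tau_1$.

Choose $\tau_2>\tau_1+C_0+1$ in the same way as $\tau_1$. By Steps 1–3, the trajectory of $a^*$ has infinitely many transversal upward crossings of $w=\omega$ after $\tau_2$. Each continues to a curve $c(a)$ as $a$ decreases. Since $E>0$ along it, this curve can end only at a tangency.

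For $\gamma>6$ there are no tangencies. For $\gamma\le6$, a tangency would give a curve of indirect passages with $\tau_1<s(a)<c(a)$. This order persists, because $w\ne\omega$ at passages. So $s(a)$ stays bounded and gives an indirect passage of $a^*$ after $\tau_1$, which we have excluded.

All the crossings therefore continue to $a_1$ and remain distinct. But the trajectory of $a_1$ is analytic and falls in finite time, so it has only finitely many crossings. This is a contradiction. ∎

## 5. Small central density

The next proposition completes the proof of Theorem 1.

**Proposition 5.1.** *Every sufficiently small $a>0$ belongs to $\mathcal F$.*

### 5.1. The correction left by the viscous core

**Lemma 5.2.** *Fix a point of the cavity orbit before which $E>-2$, and let $K_1$ be the value of $K$ there. As $a\to0$, the trajectories approach that point, with $\varepsilon\to0$. When $K=K_1$, the value of $m$ differs from its limit by $O(\varepsilon)$, and*
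$$w=c_0+c_1\varepsilon+\zeta,\qquad|\zeta|\asymp\big(\varepsilon\log(1/\varepsilon)\big)^{1+\vartheta},\tag{5.1}$$
*with $c_0,c_1$ independent of $a$.*

*Proof.* Put $F=P+D$, $N=Jm=Jw-F$, $\xi=K^{1/\gamma}$ and $g(w)=2w^2/(1+w)$. Note that $g(\beta)=\beta-p_c$. Then
$$\frac{dN}{dJ}=g(w),\qquad J\frac{d\xi}{dJ}=\xi\Big(\vartheta-\frac{2v}{1+w}\Big),\qquad (v^\gamma)^{\cdot}=-\gamma(F-3w)v^\gamma+\gamma KJ.\tag{5.2}$$

*The case $a=0$.* We mark this solution with a superscript $0$. Here $P=0$. Initially $\dot w>0$, and this persists, since $\dot w=0$ would imply $\ddot w=vJw(1-w)>0$. So $\dot F\ge cJ$, and $v^0$ decays exponentially in $J$. Hence $N^0=g(\beta)J+N_\infty+O(e^{-cJ})$ for a constant $N_\infty$.

*The pressure builds up.* Fix large $J_0$ and $C_1$, and put $\ell=\log(1/a)$ and $J_1=C_1\ell$. At $J_0$ the solution is $O(a)$-close to the previous one, and $K\asymp a$. On $[J_0,J_1]$ we make the bootstrap assumption $|w-w^0|+|N-N^0|\le a^{1/(2\gamma)}$. Then
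$$F-3w=p_cJ+O(1),\qquad \xi=\varrho J^\vartheta(1+O(1/J)),\qquad\varrho:=\xi(J_1)J_1^{-\vartheta}\asymp a^{1/\gamma}.$$
The last equation of (5.2) is linear in $v^\gamma$. Write $v^\gamma=v_1^\gamma+v_2^\gamma$, where $v_1^\gamma$ solves the homogeneous equation and $v_2(J_0)=0$. Then
$$e^{-CJ}\lesssim v_1\lesssim e^{-cJ},\qquad v_2=p_c^{-1/\gamma}\varrho J^\vartheta(1+O(1/J)).$$
Compare the equations for $\log v_1$ and $\log v^0$, using $|w-w^0|\le|v_1-v^0|+v_2$. This gives
$$|v_1-v^0|\lesssim Je^{-cJ}\Big(\varrho J^2+\int_{J_0}^J|v_1-v^0|\Big).$$
By Gronwall's inequality, $\int_{J_0}^{J_1}|v_1-v^0|\lesssim\varrho$. So $|w-w^0|+|N-N^0|\lesssim\varrho\ell^2$, which closes the bootstrap.

Integrating the equation for $N$ now gives
$$N(J_1)=g(\beta)J_1+N_\infty-g'(\beta)\int_{J_0}^{J_1}v_2+g'(\beta)\int_{J_0}^{J_1}(v_1+v_2-v)+O(\varrho).$$
We have $v_1+v_2-v\asymp\min(v_1,v_2)$, and $v_1\ge v_2$ for $J\le c\ell$. So the last integral is $\asymp\varrho\ell^{1+\vartheta}$. Thus, at $J_1$,
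$$m=g(\beta)-\frac{g'(\beta)p_c^{-1/\gamma}}{1+\vartheta}\,\xi+\varepsilon N_\infty+\varepsilon Z_1,\qquad Z_1\asymp\varrho\ell^{1+\vartheta}.\tag{5.3}$$

*Along the cavity orbit.* On $[J_1/2,J_1]$ we have $p=p_c+O(1/J)$, so $\delta\le-c$ and the equation for $E$ is damped. Hence $E=-Q/\delta+O(\varepsilon)$ from $J_1$ on, as long as the solution stays near the cavity orbit. Solving $v=\xi(w-m-\varepsilon D)^{-1/\gamma}$ for $w$ gives
$$w=\beta-\xi\,\big(U_0(\xi,m)+\varepsilon U_1(\xi,m)+O(\varepsilon^2)\big),\tag{5.4}$$
with $U_0,U_1$ smooth and $\partial_mU_0\ne0$.

The cavity orbit is a smooth graph $m=\phi_0(\xi)$, whose linear part is given by the first two terms of (5.3). Substitute $m=\phi_0(\xi)+\varepsilon\phi_1(\xi)+\varepsilon Z$ into $dm/d\log J=g(w)-m$. The terms of order $\varepsilon$ that do not contain $Z$ are divisible by $\xi$. Cancelling them is therefore a regular linear differential equation for $\phi_1$, which we solve with $\phi_1(0)=N_\infty$. While $|Z|\le1$, what remains is
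$$\frac{dZ}{d\log J}=O(\xi)Z+O(\xi\varepsilon).$$
By (5.2), $\int\xi\,d\log J\lesssim1$ and $\int\xi\varepsilon\,d\log J\lesssim\varrho$. So $Z\asymp\varrho\ell^{1+\vartheta}$ until $K=K_1$. At that point $\varrho\asymp\varepsilon^\vartheta$ and $\ell\asymp\log(1/\varepsilon)$. Since $1+\vartheta<2$, (5.4) gives (5.1). ∎

If the cavity orbit ends with $w_-<w<w_+$, then $E\to-\infty$ along it, and Proposition 5.1 follows. By Lemma 3.3, this settles $\gamma>6$.

It remains to treat the case where $\gamma\le6$ and the cavity orbit ends at $S_+$. Suppose that a sequence of trajectories with $a\to0$ does not fall. We show that they cross $S_+$ with uniform smoothness, and then that this contradicts (5.1). In the language of [11, 12], they would be canards of a folded node.

### 5.2. Uniform smoothness at $S_+$

Shift $\tau$ to a variable $t$ with $K=K_+$ at $t=0$, and let $\varepsilon_0=\varepsilon(0)$. Bars denote the limit trajectory. For $t<0$ it is the cavity orbit. For small $t>0$ it is supersonic, since on a subsonic arc (2.3) would give $\dot h<0$.

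On the sonic line, with $E_*=(A+1+w)/(\gamma+1)$, we have $\dot\delta=v(\gamma+1)(E_*-E)$. At $S_+$,
$$\Gamma/v=(\gamma+1)E(E-E_*)-Q'(E-A).$$
This is positive at $E=0$ and at $E=E_*$, and negative at $E=1/\gamma<E_*$. So it has two distinct roots in $(0,E_*)$.

After multiplying (3.1) by $\delta$, the point $S_+$ becomes a node. Each root $e$ gives an eigendirection $Q=-e\delta$ with eigenvalue $v(\gamma+1)(E_*-e)$. Hence $\bar E=e+O(|t|^c)$ as $t\uparrow0$, for one root $e$ and some $0<c\le\frac12$.

Let $e'$ be the other root. With coefficients evaluated at $S_+$, set
$$k=\frac{E_*-e'}{E_*-e}\in(0,\infty)\setminus\{1\},\qquad \kappa_0=v(\gamma+1)(E_*-e),$$
$$Y=\frac{\gamma+1}{\kappa_0}\big(w-w_+-v(e-A)t\big).$$
To leading order $\delta=\kappa_0(t-Y)$ and $E=e+(E_*-e)\dot Y$. If $t$, $Y$ and $\sqrt{\varepsilon_0}$ are given the same order, the leading part of $\varepsilon\dot E=Q+\delta E$ is
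$$\frac{\varepsilon_0}{\kappa_0}\,\ddot Y=(t-Y)\dot Y-kY.\tag{5.5}$$

**Lemma 5.3.** *Along a subsequence, all derivatives of $E$ are uniformly bounded on some fixed interval $[-\eta,\eta]$.*

*Proof.* **Step 1. The sign of $\delta$ is that of $t$ when $|t|\ge C\sqrt{\varepsilon_0}$.**

Otherwise $\delta=0$ and $\dot\delta\ge0$ at some such time $t_1$. There $E\le E_*<2$ and $w=w_s$, so $Q\operatorname{sgn}t_1\le-c|t_1|$. Move away from $t=0$. While $|E|\le2$ and $|t-t_1|\le c'|t_1|$, the function $E$ decreases at rate at least $c|t_1|/\varepsilon_0$. For large $C$ it reaches $-2$, a contradiction.

**Step 2. $|\partial_t^jE|\lesssim_j(|t|+\sqrt{\varepsilon_0})^{-j}$.**

Let $H=\frac12\varepsilon\dot E^2+\int_0^E\Gamma(w,\cdot)+C$. Since $E\ge-2$, we have $H\gtrsim\varepsilon\dot E^2+1+|E|^3$. By (2.4),
$$\dot H=\delta\dot E^2+O\big((1+|E|)H\big).$$
The integral $\int|E|\,dt$ is bounded. For $|t|\le C\sqrt{\varepsilon_0}$ we have $\delta\lesssim\sqrt{\varepsilon_0}$, because $\dot\delta\le C$. Gronwall's inequality, forward from $-\eta$ and backward from $\eta$, now bounds $H$.

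So $E$ is bounded and $Q+\delta E=O(\sqrt{\varepsilon_0})$. Since $Q=Q(w_s)+O(\delta)$, this gives $|\delta|\asymp|t|$ for $|t|\ge C\sqrt{\varepsilon_0}$, after increasing $C$. In that range, rescale time by $|t|$ and argue as for (T). In the remaining range, rescaling by $\sqrt{\varepsilon_0}$ gives a regular equation.

**Step 3. Comparison with the cavity orbit.**

Use $x=\log(K/K_+)$ as the variable. Put $W=w-\bar w$ and $M=m-\bar m+\varepsilon_0\bar D(0^-)$. For $x\le-C\sqrt{\varepsilon_0}$ both states are subsonic, so $f(w)=-\Theta W-(m-\bar m)$ with $\Theta\gtrsim|x|$. Since $D=3w+bw'/v$, equations (2.2) give
$$\varepsilon\tfrac bvW'=-(\Theta+O(\varepsilon))W-M+O(\varepsilon|x|^c),\qquad M'=g_1W+O(|M|+\varepsilon).$$
Here $g_1$ is a difference quotient in $w$ of $(2w^2-(1+w)\bar m)/b$. Its derivative is bounded. It is positive because $4w>m$ and $\dot m<0$ at $S_+$.

Thus $\mathcal E=M^2+\varepsilon g_1\frac bvW^2$ satisfies $\mathcal E'\lesssim\mathcal E+\varepsilon_0^2|x|^{2c-1}$. By Lemma 5.2, $\mathcal E=O(\varepsilon_0^2)$ at the left end. Hence $M=O(\varepsilon_0)$, and the first equation gives
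$$|W|\lesssim\varepsilon_0/|x|.\tag{5.6}$$

**Step 4. There is $\eta_0>0$ with the following property. If $|E-e|\le\eta_0$ on $[-r,r]$, where $C\sqrt{\varepsilon_0}\le r\le\eta$, then $|\partial_t^jE|\lesssim_jr^{-j}$ there.**

Rescale the interval to $[-1,1]$, and write $E_j$ for the rescaled derivatives. Differentiating $\varepsilon\dot E=Q+\delta E$ a total of $n+1$ times gives
$$\varepsilon r^{-2}E_n''=\alpha_nE_n'+\big((n+1)\dot\delta+O(1)\big)E_n+\mathcal R_n$$
for some coefficient $\alpha_n$. The $O(1)$ term is bounded independently of $n$ as $\varepsilon\to0$. The remainder $\mathcal R_n$ is a sum of products of $E_1,\dots,E_{n-1}$ of total order at most $n$, with bounded coefficients.

For small $\eta$ and $\eta_0$ we have $\dot\delta\ge\kappa_0/2$. Fix $n$ so that the coefficient of $E_n$ is at least $1$. The Landau–Kolmogorov inequalities give
$$\|\mathcal R_n\|_\infty\lesssim\eta_0\|E_n\|_\infty+1+\|E_n\|_\infty^{1-1/n}.$$
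Step 2 bounds $E_n(\pm1)$. So the maximum principle bounds $E_n$ if $\eta_0$ is small. Higher orders follow by induction, with no further smallness.

**Step 5. Conclusion.**

Take $\eta$ so small that $|\bar E-e|\le\eta_0/2$ on $[-\eta,0)$. Let $t_1$ be the first time at which $|E-e|=\eta_0$. By Step 4, it suffices to exclude $t_1\to0$.

In that case, rescale $t$ and $Y$ by $|t_1|+\sqrt{\varepsilon_0}$. By Step 2, a subsequence converges to a Lipschitz solution of
$$\tilde\varepsilon Y''=(s-Y)Y'-kY,\qquad\tilde\varepsilon\ge0 .$$
The convergence is smooth for $s\neq0$, and everywhere if $\tilde\varepsilon>0$.

Suppose $\tilde\varepsilon>0$. By (5.6) and interpolation, $Y$ and $Y'$ tend to $0$ at $-\infty$. The quantity $\tilde\varepsilon Y'^2+kY^2$ is nonincreasing there, so $Y\equiv0$.

Suppose $\tilde\varepsilon=0$. Then (5.6) gives $Y=0$ for $s\le0$. If $t_1>0$, Step 4 shows that $Y$ is smooth on $[-1,1]$, hence flat at $0$. The equation $(s-Y)Y'=kY$ then forces $Y=0$ on $[0,1]$.

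In every case $E(t_1)\to e$, which is a contradiction. ∎

### 5.3. End of the proof of Proposition 5.1

Work in the variable $x$ on a small interval $[x_0,x_1]$ around $0$. From now on, $\varepsilon$ and $\zeta$ are the numbers in (5.1) at $x_0$. The equation for $w$ is
$$Q+\delta\Big(A+\frac{bw'}v\Big)=\varepsilon\,e^{-\int_{x_0}^x(1+w)/b}\;b\,\Big(A+\frac{bw'}v\Big)',\qquad\delta=v-\gamma K_+e^xv^{-\gamma}.\tag{5.7}$$
By Lemma 5.3, $w\to\bar w$ in $C^\infty$. By (5.5), the linearisation of the left side at $\bar w$ is a nonvanishing multiple of $\mathcal L=x\partial_x-k(x)$, where $k(0)=k$. For $j>\sup k(x)$,
$$\|r\|_{C^j}\lesssim\|\mathcal Lr\|_{C^j}+|r(x_0)|.\tag{5.8}$$
Indeed, differentiating $j$ times gives this bound with $\|r\|_{C^{j-1}}$ in place of $|r(x_0)|$. Compactness then gives (5.8), since a $C^j$ element of the kernel that vanishes at $x_0$ is zero.

*An expansion of $w$.* For $r=w-\bar w$, (5.8) gives $\|r\|_{C^j}\lesssim\varepsilon+\|r\|_{C^{j+1}}^2$. By interpolation with the higher norms, $r=O(\varepsilon)$ in every $C^j$.

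Because of the logarithm in (5.1), the monomials $\varepsilon^i\zeta^j$ all have different orders of magnitude. List them as $1=\mu_0\gg\mu_1\gg\cdots$. Suppose that $w=\sum_{l<n}\mu_lw_l+r$, with fixed smooth $w_l$ and $r=o(\mu_{n-1})$ in $C^\infty$. The residual of the sum in (5.7) has an expansion in the $\mu_l$ and is $o(\mu_{n-1})$. So it is $O(\mu_n)$, and the same reasoning applies to $r(x_0)$. By (5.8),
$$\|r\|_{C^j}\lesssim\mu_n+\varepsilon\|r\|_{C^{j+2}}.$$
Iterating in $j$ gives $r=O(\mu_n)$, so a subsequence of $r/\mu_n$ converges in $C^\infty$.

By induction, (5.7) has a formal solution $\sum\varepsilon^i\zeta^jw_{ij}(x)$ in two independent variables $\varepsilon$ and $\zeta$, with smooth coefficients. It satisfies $\mathcal Lw_{01}=0$ and $w_{01}(x_0)=1$. Thus $w_{01}\asymp|x|^k$ for $x<0$, and smoothness forces $k$ to be an integer. This is already a contradiction unless $k\in\{2,3,\dots\}$.

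*Integer $k$.* The Hermite computation below is of the type used for the folded node in [12, 13].

Expand the formal solution at $x=0$. Replace the parameters $(\varepsilon,\zeta)$ by $(\varepsilon_0,\theta)$, where $\theta$ is the coefficient of $x^k$ in $w-\bar w$. This change is formally invertible. Give $x,\varepsilon_0,\theta$ the weights $1,2,1-k$.

For $l\ne k$, equation (5.7) determines the coefficient of $x^l\varepsilon_0^i\theta^j$ in $w-\bar w$ from those with smaller $i+j$, or with the same $(i,j)$ and smaller $l$. If $w-w_+$ has weight at least $1$, so do both sides of (5.7). By induction, only weights at least $1$ occur. The part of weight $1$ solves (5.5). After normalising $\varepsilon_0=\kappa_0$, we obtain a formal solution $Y=\sum_{j\ge1}\theta^jY_j(t)$ of
$$Y''-tY'+kY=-YY',$$
with polynomial coefficients and $Y_1=H_k$. Here $H_j$ is the monic Hermite polynomial, which satisfies $H_j''-tH_j'=-jH_j$.

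Let $\langle\cdot\rangle$ denote the standard Gaussian mean. Recall that
$$\langle H_iH_jH_l\rangle=\frac{i!\,j!\,l!}{(s-i)!\,(s-j)!\,(s-l)!},\qquad 2s=i+j+l,$$
when $s$ is an integer with $s\ge i,j,l$, and that the mean is zero otherwise.

Solvability for $Y_2$ requires $\langle H_k^2H_{k-1}\rangle=0$. This fails for odd $k$. For even $k$,
$$Y_2=cH_k+k\sum_{j\text{ odd}}\frac{\langle H_kH_{k-1}H_j\rangle}{j!\,(j-k)}H_j .$$
Solvability for $Y_3$ requires $0=\langle(H_kY_2)'H_k\rangle=\langle H_kH_{k+1}Y_2\rangle$. Writing $j=2n+1$, this is a positive multiple of
$$\sum_{n=0}^{k-1}\frac{\binom{2n+1}{n}}{(2n+1-k)\;n!\,(n+1)!\,(k-1-n)!\,(k-n)!}.$$
The map $n\mapsto k-1-n$ only changes the sign of the denominator, and the numerator is strictly increasing. So the sum is positive. This contradiction proves Proposition 5.1, and with it Theorem 1. ∎

## 6. Finite-energy blow-up

We cut off the profile and correct finitely many unstable modes, following the general scheme of [2, 3, 14]. In this section $t$ is the physical time.

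### 6.1. Lagrangian formulation

Define the radial coordinate $z\in\mathbb R^3$ by $|z|^3=3\int_0^{|x|}\rho r^2dr$. Let $\mathcal Af(z)$ be the mean of $f$ over the ball of radius $|z|$. Put $V=1/\rho$ and $G=V^{-\gamma}-\operatorname{div}u$, so that $-G$ is the effective viscous flux. Then $|x|=|z|(\mathcal AV)^{1/3}$ and $u=-Wx$, and (1.1) gives
$$\begin{aligned}\partial_t\log V&=-D,\\ \partial_tG&=V^{-1}\operatorname{div}_z\big((\mathcal AV)^{4/3}\nabla_zG\big)+\gamma V^{-\gamma}D+(D-2W)^2+2W^2,\end{aligned}\tag{6.1}$$
where now $D=G-V^{-\gamma}$ and $W=\mathcal A(DV)/(3\mathcal AV)$. No derivative of $V$ occurs, because
$$\nabla\mathcal AV\cdot\nabla G=3(V-\mathcal AV)\,|z|^{-1}\partial_{|z|}G.\tag{6.2}$$

Let $\kappa=\beta-\frac1{3\gamma}$ and $\Lambda=(|t|^{2\kappa}+|z|^2)^{1/(2\kappa)}$. By (1.3), the self-similar solution has $\bar V\asymp\Lambda^{1/\gamma}$ and $|\bar G|\lesssim\Lambda^{-1}$, and each $z$-derivative gains a factor $\Lambda^{-\kappa}$. It is smooth up to $t=0$ for $z\ne0$. Its diffusivity is $\asymp\Lambda^{2\kappa-1}$, so the diffusion is uniformly parabolic at length scale $\Lambda^\kappa$ and time scale $\Lambda$.

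For a perturbation $\phi=(\psi,g)$ of $(\log V,G)$, put $|\phi|=|\psi|+\Lambda|g|$. Linearising (6.1) at $(\bar V,\bar G)$ gives
$$\big(\partial_t\psi+\gamma\bar V^{-\gamma}\psi,\ \partial_tg-\mathcal Dg\big)=\mathcal C\phi+f,\tag{6.3}$$
where $\mathcal D$ is the diffusion operator and $f=(f_1,f_2)$ is a source. The first component of $\mathcal C\phi$ is $-g$. The second involves only multiplications and $\mathcal A$. Since $\mathcal A\Lambda^s\lesssim\Lambda^s$ for $s>-3\kappa$,
$$|\mathcal C\phi|(z)\lesssim\Lambda^{-1}\sup_{|z'|\le|z|}|\phi|(z').\tag{6.4}$$

Fix $\alpha\in(0,1)$. Let $\|\cdot\|_{j,s}$ be the supremum over $(t,z)$ of $\Lambda^{-s}$ times the spatial $C^{j+\alpha}$ norm on the ball $B(z,\frac12\Lambda^\kappa)$, rescaled to unit size. For $\sigma>0$ set
$$\|\phi\|_{\mathcal X}=\|\psi\|_{0,\sigma}+\|g\|_{2,\sigma-1},\qquad\|f\|_{\mathcal Y}=\|f_1\|_{0,\sigma-1}+\|f_2\|_{0,\sigma-2}.$$
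We use two standard local estimates for uniformly parabolic equations with coefficients in $L^\infty_tC^\alpha_z$. A bounded source gives an $L^\infty_tC_z^{1+\alpha}$ bound. A source in $L_t^\infty C_z^\alpha$ gives an $L_t^\infty C_z^{2+\alpha}$ bound [15].

**Lemma 6.1.** *For some $\sigma>0$, there is a linear map sending $f$ to a solution $\phi$ of (6.3) on $[-T,0)$ with $\phi(-T)\in C_c^\infty$ and*
$$\|\phi\|_{\mathcal X}+T^{-\sigma}\sup|\phi|\le C\|f\|_{\mathcal Y},$$
*where $C$ is independent of $T$.*

*Proof.* By scaling, take $T=1$ and $\|f\|_{\mathcal Y}=1$.

*The decoupled evolution.* Since $\bar V^{-\gamma}\gtrsim\Lambda^{-1}$, there is $\nu\in(0,\frac12)$ such that
$$\exp\Big(-\gamma\int_s^t\bar V^{-\gamma}\Big)\le\Big(\frac{\Lambda(t)}{\Lambda(s)}\Big)^\nu .\tag{6.5}$$
For large $M$, the functions $(M|t|+\Lambda)^{\nu-1}$ and $(M|t|+\Lambda)^{-1}$ are supersolutions of $\partial_t-\mathcal D$. So the evolution $U_0$ defined by the left side of (6.3) preserves, up to a fixed constant, each of the bounds $|\phi|\le\Lambda^\nu$ and $|\phi|\le1$.

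*Finitely many unstable modes.* Let $X$ be the space of continuous radial $\phi$ at $t=-1$ with $|\phi|=o(\Lambda^\nu)$ at infinity, normed by $\sup\Lambda^{-\nu}|\phi|$. Let $S$ be the unforced evolution (6.3) from $t=-1$ to $t=-\frac12$, followed by the self-similar rescaling back to $t=-1$. Define $S_0$ in the same way from $U_0$. Then $\|S_0^n\|\lesssim2^{-\nu n}$.

By Duhamel's formula, $S-S_0$ is compact. Indeed, it gains the factor $\Lambda^{-1}$ at infinity by (6.4). It is locally equicontinuous by parabolic smoothing, because its first component is a weighted time integral of $g$. So outside any disc of radius greater than $2^{-\nu}$, the spectrum of $S$ consists of finitely many eigenvalues of finite multiplicity.

Choose $\sigma\in(0,\nu)$ such that no eigenvalue has modulus $2^{-\sigma}$. Let $\Pi$ be the spectral projection onto the eigenvalues of larger modulus. The rescaled solution at $t=-2^{-n}$ satisfies $\phi_{n+1}=S\phi_n+q_n$, with $\|q_n\|_X\lesssim2^{-\sigma n}$. Require
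$$\Pi\phi_0=-\sum_{n\ge0}S^{-n-1}\Pi q_n .$$
By density, this can be achieved with $\phi_0$ in a fixed finite-dimensional subspace of $C_c^\infty$. Then $\|\phi_n\|_X\lesssim2^{-\sigma n}$, that is, $|\phi|\lesssim|t|^{\sigma-\nu}\Lambda^\nu$.

*Pointwise and Hölder bounds.* By (6.4), the right side of (6.3) at time $s$ is bounded by a constant times $\min(|s|^{\sigma-1},|s|^{\sigma-\nu-1}\Lambda^\nu)$. Apply $U_0$, using the first bound when $|s|\le\Lambda(t,z)$ and the second otherwise. This gives $|\phi|\lesssim\min(\Lambda,1)^\sigma$.

The first parabolic estimate now bounds $\|g\|_{1,\sigma-1}$. Integrating the equation for $\psi$, with (6.5) and $\sigma<\nu$, bounds $\|\psi\|_{0,\sigma}$. The second parabolic estimate then bounds $\|g\|_{2,\sigma-1}$. ∎

### 6.2. Proof of Theorem 2

*An approximate solution.* Interpolate smoothly between $(\bar V,\bar G)$ on $|z|\le1$ and $(1,1)$ on $|z|\ge2$, in such a way that $\int DV\,dz=0$ at $t=0$. The residual in (6.1) at $t=0$ is then supported in $1\le|z|\le2$. Subtract $t$ times this residual from $(\log V,G)$, and call the result $(V^\sharp,G^\sharp)$. Its residual vanishes for $|z|\le1$ and is $O(|t|)$ in $C^\alpha$.

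From now on replace $\Lambda$ by $\min(\Lambda,1)$ in the norms. Let $\mathcal L^\sharp$ be the linearisation of (6.1) at $(V^\sharp,G^\sharp)$ on $[-T,0)$.

*A right inverse.* Choose three radial cutoffs:

- $\chi_1$ equals $1$ near $0$ and is supported in $|z|<\frac12$;
- $\chi_2$ equals $1$ on $|z|\le\frac34$ and is supported in $|z|<1$;
- $\chi_3$ vanishes near $0$ and equals $1$ near $\operatorname{supp}(1-\chi_1)$.

Let $R_{\rm in}$ be the map of Lemma 6.1. Let $R_{\rm out}$ solve $\partial_t\psi=f_1$ and $\partial_tg-\mathcal D'g=f_2$ with zero data. Here $\mathcal D'$ is uniformly elliptic with smooth bounded coefficients, and agrees with the diffusion operator of $\mathcal L^\sharp$ on $\operatorname{supp}\chi_3$. Put
$$R_0f=\chi_2R_{\rm in}(\chi_1f)+\chi_3R_{\rm out}((1-\chi_1)f).$$

The error $\mathcal L^\sharp R_0f-f$ vanishes near $z=0$. It is controlled by the supremum of $|\phi|$ for both pieces, the $C^{1+\alpha}$ norms of their $g$-components away from the origin, and the $C^\alpha$ norm of the outer $\psi$. By Lemma 6.1, the maximum principle and interpolation, these are all $O(T^c)\|f\|_{\mathcal Y}$ for some $c>0$. For small $T$, a Neumann series therefore gives a right inverse $\mathcal Y\to\mathcal X$ of $\mathcal L^\sharp$, bounded uniformly in $T$. The initial data it produces lie in $C_c^\infty$.

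*The nonlinear problem.* By (6.2), and since $\sigma>0$, the nonlinear remainder $\mathcal Q$ satisfies
$$\|\mathcal Q(\phi)-\mathcal Q(\phi')\|_{\mathcal Y}\lesssim(\|\phi\|_{\mathcal X}+\|\phi'\|_{\mathcal X})\,\|\phi-\phi'\|_{\mathcal X}$$
near zero. The residual is $O(T)$ in $\mathcal Y$. For small $T$, the contraction principle gives a solution $V=V^\sharp e^\psi$, $G=G^\sharp+g$ of (6.1) on $[-T,0)$ with
$$|\psi|+\Lambda|g|\lesssim\Lambda^\sigma.\tag{6.6}$$

At $t=-T$, both $V-1$ and $G-1$ lie in $C_c^\infty$. So $\rho_0>0$, and both $\rho_0-1$ and $\operatorname{div}u_0$ lie in $C_c^\infty$. Outside a ball $u_0$ is a multiple of $x/|x|^3$, so $u_0\in H^\infty$.

The local $H^\infty$ solution of (1.1) with these data is radial and solves (6.1). The Schauder estimate and Gronwall's inequality, applied to the difference, show that it coincides with the solution just constructed. A smooth solution continues as long as $\int\|\nabla u\|_{L^\infty}dt<\infty$ [16], so it exists on all of $[-T,0)$.

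Finally, $\Lambda\asymp|t|$ on every region $|z|\le C|t|^\kappa$. So (6.6) gives the convergence stated in Theorem 2. In particular, $\rho(t,0)\sim R(0)|t|^{-1/\gamma}\to\infty$. ∎
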